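\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\conv}{\mathrm{conv}}

\title{Computing Three-Dimensional Convex Hulls\\ Deterministically in $O(n(\log\log n)^3)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Constructing the convex hull of $n$ points in three dimensions takes $\Theta(n\log n)$ time in algebraic models of computation. In the plane, a weak promise on the order of the input breaks this barrier. In space, even presorting does not. What does help is the assumption that the coordinates are integers that fit in a machine word: under it, Chan and P\u{a}tra\c{s}cu achieve $n\cdot 2^{O(\sqrt{\log\log n})}$ expected time. Their algorithm relies on random sampling. To our knowledge, the best deterministic bound has remained the $O(n\log n)$ of Preparata and Hong from 1977.

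We give a deterministic word RAM algorithm that runs in $O(n(\log\log n)^3)$ time for every word size. If the hull has $h$ vertices, the time drops to $O(n(\log\log h)^3)$.

The main ingredient is a fast deterministic substitute for random sampling. In any fixed dimension, and for $r$ up to a small power of $n$, we distribute $n$ integer points over $r^{O(1)}$ convex cells so that the cells met by any hyperplane hold at most $n/r$ of the points. This takes $O(n(\log\log r)^2)$ time, where the classical construction takes $O(n\log r)$. It gives $(1/r)$-approximations for all semialgebraic ranges of constant complexity within the same time.
\end{abstract}

\section{Introduction}

Let $P$ be a set of $n$ points in $\R^3$. We wish to compute its convex hull $\conv(P)$, that is, its facets and their adjacencies. Preparata and Hong~\cite{PH77} do so in $O(n\log n)$ time, which is optimal for algebraic computation trees already in the plane~\cite{BenOr83}. Any faster algorithm must therefore assume something about its input.

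\paragraph{Promises on the order.}
A planar hull takes linear time if the points arrive sorted~\cite{Andrew79,Graham72}. Aghamolaei, Buchin, Chan, Conradi, van der Hoog, Keikha, Phillips, and Raichel~\cite{Promise26} recently showed that $o(n\log n)$ time is possible even if only the hull vertices are promised to be in order. They obtain $O(n\sqrt{\log n})$ time deterministically and $n\cdot2^{O(\sqrt{\log\log n})}$ time with randomisation. Sortedness does not carry over to space. Seidel~\cite{Seidel85} proved an $\Omega(n\log n)$ bound for three-dimensional hulls of points presorted along any constant number of directions; see~\cite{Presort26} for a classification of geometric problems from this viewpoint.

\paragraph{Promises on the precision.}
On the word RAM, the coordinates are integers that fit in a word. Planar hulls then reduce to integer sorting, which takes $O(n\log\log n)$ time deterministically~\cite{Han04} and $O(n\sqrt{\log\log n})$ expected time~\cite{HT02}. For three-dimensional hulls, Chan and P\u{a}tra\c{s}cu obtained first $O(n\log n/\log\log n)$~\cite{CP1} and then $n\cdot2^{O(\sqrt{\log\log n})}$~\cite{CP2} expected time. As observed in~\cite{Promise26}, the latter bound and the randomised planar one come from similar double recursions. Planar Delaunay triangulations, a special case, reduce to sorting~\cite{BM11,LM12}, but that reduction depends on nearest neighbours and does not cover general hulls.

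\paragraph{Further related work: deterministic sampling.}
Both algorithms of Chan and P\u{a}tra\c{s}cu draw a random sample and locate the other points relative to its hull. Their point location is deterministic; the obstacle is the sample. Its usual deterministic replacement is a $(1/r)$-net or $(1/r)$-approximation. For $r$ up to a small power of $n$, these take $O(n\log r)$ time through Matou\v{s}ek's simplicial partitions~\cite{Mat92}. A subproblem that is $r$ times smaller thus costs $\log r$ per point, and the total is $n\log n$ again, however fast we locate points. This leaves the following question.

\begin{problem}\label{prob:main}
Can the convex hull of $n$ integer points in three dimensions be computed deterministically in $o(n\log n)$ time on the word RAM?
\end{problem}

\paragraph{Contribution.}
We solve Problem~\ref{prob:main} in $O(n(\log\log n)^3)$ time (Theorem~\ref{thm:main}). The bound holds for every word size, and it is also smaller than the randomised bound of~\cite{CP2}. It follows from a result in any fixed dimension: a weak form of simplicial partition can be computed in $O(n(\log\log r)^2)$ time (Theorem~\ref{thm:partition}). Appendix~\ref{app} derives the output-sensitive bound and the bound for approximations.

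Section~\ref{sec:reduction} reduces hulls to partitions. Section~\ref{sec:tree} defines a partition tree of depth $t=\Theta(\log r)$ whose nodes read only an $O(1/t)$ fraction of the bits of their points. Section~\ref{sec:build} builds the tree with $t$ points packed into $O(1)$ words. The tree is not known in advance: each node chooses its own hyperplanes from the packed points that reach it, and it has no time to look at those points one by one.

We build on several known ideas. That a step either makes combinatorial progress or gains precision is the principle of~\cite{CP1,CP2}. Our recursion on the precision is modelled on the half-GCD algorithm~\cite{Sch71}. Regrouping packed data by transposition is due to Han~\cite{Han01}, and its reversal appears in~\cite{CP2}. Repeated halving is the standard route to deterministic approximations~\cite{Chazelle00,Mat95}, and choosing test hyperplanes in the dual follows~\cite{Mat92}. Planar separators have been used before to control the size of hull and shallow-cutting subproblems~\cite{CT16,Dehne95}.

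\section{Preliminaries}

The machine has words of $w\ge\log n$ bits and supports addition, subtraction, multiplication, integer division, shifts and bitwise operations. Arithmetic on $O(w)$-bit integers then takes constant time. We fix a power of two $U=\Theta(w)$, known to the algorithm, such that $U\ge\log n$ and all coordinates have absolute value below $2^U$. Logarithms are binary, and the dimension $d$ is a constant. We assume \emph{general position}: no $d+1$ input points lie on a hyperplane. Appendix~\ref{app} comments on this assumption.

\paragraph{Defining partitions.}
We need less than a simplicial partition offers. In particular, our classes may have different sizes.

\begin{definition}
An \emph{$r$-partition} of an $n$-point set $P\subset\Z^d$ splits $P$ into \emph{classes}. Each class comes with a \emph{cell} that contains it, given by $O(\log r)$ strict linear inequalities with $O(w)$-bit integer coefficients. For every hyperplane, the classes whose cells it meets contain at most $n/r$ points in total. The \emph{size} of the partition is its number of classes.
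\end{definition}

Cells may overlap, and a cell may be all of $\R^d$.

\paragraph{Spanned forms.}
Put $D=d+1$. For a finite set $Y\subset\Z^D$, let $G(Y)$ consist of the non-zero vectors $g$ for which $g\cdot x=\pm\det(y_1,\dots,y_{D-1},x)$ holds identically in $x$, where each $y_i$ is in $Y$ or is a standard basis vector.

\begin{lemma}\label{lem:cara}
Every non-zero $a\in\R^D$ is a positive combination of at most $D$ vectors $g_i\in G(Y)$ such that, for all $i$ and all $z\in Y$, the product $g_i\cdot z$ is zero or has the sign of $a\cdot z$.
\end{lemma}
\begin{proof}
Add the standard basis to $Y$, and let $F$ be the cone of all $g$ that satisfy the stated sign condition for this larger set. Then $F$ contains $a$ and lies in an orthant, so it is pointed. By Carath\'eodory's theorem, $a$ is a positive combination of at most $D$ extreme rays of $F$. Each such ray is orthogonal to $D-1$ independent vectors of the larger set, so it is generated by a member of $G(Y)$.
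\end{proof}

\paragraph{Rows and blocks.}
Let $k$ be a power of two and $kB=O(w)$. A \emph{row} with $k$ \emph{lanes} of \emph{width} $B$ stores $k$ signed integers in consecutive $B$-bit fields, using a fixed offset. The following lane-wise operations take constant time, provided that the results fit: addition, comparison, masking, multiplication by a common integer, and floor division by a common power of two. Two rows whose entries fit in width $B/2$ can be interleaved into one row with $2k$ lanes of width $B/2$, and separated again, in constant time. A row of vectors is a tuple of $D$ rows.

A \emph{block} consists of $k$ rows. It can be transposed in $O(k\log 2k)$ time by exchanging the bits of the row index and the lane index one at a time~\cite{Thorup02}. All masks for these operations can be prepared in $k^{O(1)}$ time. The next lemma is essentially from~\cite{Han01,CP2}.

\begin{lemma}\label{lem:group}
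Suppose that every lane of $N$ rows carries a $y$-bit label, stored in a parallel row, and that $B/y$ is a power of two. In $O(N\log 2k)+2^{O(ky)}$ time we can set aside at most $k2^{ky}$ rows and rearrange the lanes of the others into full rows with one label each, grouped by label. The rearrangement can be reversed, on new lane contents, in the same time.
\end{lemma}
\begin{proof}
Let $X=\sum_{j<k}\rho_j2^{jB}$ hold the labels of a row. Modulo $2^{y(2k+1)}-1$ we have $2^{jB}\equiv2^{y\pi(j)}$, where $\pi(j)=jB/y\bmod(2k+1)$. The map $\pi$ is injective because $2k+1$ is odd. So the residue of $X$ has the labels as separate base-$2^y$ digits. It determines $X$ and has at most $3ky$ bits.

Bucket the rows by this residue. In each of the at most $2^{ky}$ non-empty buckets, form blocks and set aside the fewer than $k$ remaining rows. After we transpose a block, each of its rows has a single label, and we bucket the rows by that label. To reverse the process, we remember the blocks and transpose them again.
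\end{proof}

\section{Warm up: From partitions to convex hulls}\label{sec:reduction}

In this section $d=3$, and no word packing is used. We assume that $r$-partitions of size $r^{O(1)}$ can be computed in $O(n\varphi(n))$ time whenever $4\le r\le n^\delta$. Here $\delta>0$ is a constant and $\varphi\ge1$ is non-decreasing. One partition lets us split the problem into much smaller ones that share only a few points.

\begin{lemma}\label{lem:split}
There is a constant $\gamma>0$ such that, for sufficiently large $n$, we can compute in $O(n\varphi(n))$ time disjoint subsets $S,P_1,\dots,P_m$ of $P$, with $m\ge1$, such that
\begin{enumerate}
\item[(i)] $|S\cup P_i|\le n^{1-\gamma/2}$ for all $i$, and $m|S|\le n^{1-\gamma/3}$;
\item[(ii)] $\conv(S)$ is three-dimensional, and its interior contains all points of $P$ that are in none of the subsets;
\item[(iii)] a closed halfspace whose interior avoids $S$ meets at most one of $P_1,\dots,P_m$.
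\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varepsilon=n^{-4\gamma}$ and compute an $r$-partition for $r=\lceil n^{6\gamma}\rceil$. Apart from moving points between lists, all further steps take $r^{O(1)}\log^{O(1)}n$ time, which is $O(n)$ if $\gamma$ is small.

\emph{A net.} Pick a representative from each class and weight it by the size of its class. In any open halfspace, the weight of the representatives and the number of points of $P$ differ by at most $n/r$. Call a set of representatives \emph{heavy} if it is cut off by an open halfspace and has weight at least $\varepsilon n/2$. There are $r^{O(1)}$ heavy sets. By averaging, some representative lies in an $\varepsilon/2$ fraction of any family of heavy sets. So the greedy algorithm finds a set $R$ of $O(\varepsilon^{-1}\log n)$ points that hits them all. We add four arbitrary points of $P$ to $R$. An open halfspace that avoids $R$ now contains at most $\varepsilon n/2+n/r\le\varepsilon n$ points of $P$.

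\emph{A separator.} Place the origin in the interior of $\conv(R)$, and let $Q=\{y: y\cdot p\le1\text{ for all }p\in R\}$ be the polar polytope. Its vertices $y$ correspond to the facet planes $y\cdot x=1$ of $\conv(R)$. A point $p$ \emph{sees} the vertex $y$ if $y\cdot p>1$. At most $\varepsilon n$ points of $P$ see any given vertex. The vertices seen by one point are those in an open halfspace, so they induce a connected subgraph of the skeleton of $Q$.

Triangulate the facets of $Q$ without new vertices. This extends the skeleton to a planar graph $\Gamma$ with $O(n^{4\gamma}\log n)$ vertices. From any planar graph with $\nu$ vertices, one can remove $O(\nu/\sqrt s)$ vertices in polynomial time so that all remaining components have at most $s$ vertices~\cite{LT80}. With $s=n^{3\gamma}$ we obtain a separator $\Sigma$ of $O(n^{5\gamma/2}\log n)$ vertices.

\emph{The subsets.} For each class, test by linear programming whether its cell meets a facet plane of $\conv(R)$. If so, put the class into $S$. This puts $O(|R|n/r)=O(n^{1-2\gamma}\log n)$ points into $S$, among them all vertices of $\conv(R)$. In any other class, no point lies on a facet plane, and all points see the same vertices as the representative. There are three cases.
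\begin{itemize}
\item They see no vertex. Then they lie in the interior of $\conv(R)$, and we discard them.
\item They see a vertex of $\Sigma$. We put them into $S$. This adds at most $|\Sigma|\varepsilon n=O(n^{1-3\gamma/2}\log n)$ points in total.
\item Otherwise, all vertices that they see lie in one component of $\Gamma-\Sigma$. We assign them to that component.
\end{itemize}
A component receives at most $s\varepsilon n=n^{1-\gamma}$ points. Combine the components greedily into $m\le n^\gamma+1$ groups with at most $2n^{1-\gamma}$ points each. These are the sets $P_i$; if no point was assigned, take $m=1$ and $P_1=\emptyset$. Since $|S|=O(n^{1-3\gamma/2}\log n)$, we have (i), and (ii) holds by construction.

For (iii), note that the halfspace has the form $\{x:y\cdot x\ge1\}$ with $y\in Q$. So $y$ is a convex combination of the origin and the corners $y_1,y_2,y_3$ of a boundary triangle of $Q$. If $p\in P_i$ lies in the halfspace, then $y_j\cdot p\ge1$ for some $j$. As $p$ lies on no facet plane, it sees $y_j$. The three corners are pairwise adjacent in $\Gamma$, so those outside $\Sigma$ lie in a single component. All such points $p$ were therefore assigned to the same component.
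\end{proof}

\begin{algorithm}
\caption{Convex hulls from partitions}\label{alg:hull}
\begin{algorithmic}[1]
\Require Set $P\subset\Z^3$ of $n$ points in general position
\Ensure The facets of $\conv(P)$, as triples of points
\State If $n$ is below a suitable constant, solve the problem directly.
\State Compute $S,P_1,\dots,P_m$ by Lemma~\ref{lem:split}.
\For{$i=1,\dots,m$}
\State Recursively compute the facets of $\conv(S\cup P_i)$. Report those with a vertex in $P_i$.
\EndFor
\State Report the triples from $S$ that are facets of all $m$ hulls.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:reduction}
Algorithm~\ref{alg:hull} computes $\conv(P)$ in $O(n\varphi(n)\log\log n)$ time.
\end{theorem}
\begin{proof}
By (ii) and (iii), the vertices of a facet of $\conv(P)$ lie in $S\cup P_i$ for some $i$. The facet is also a facet of every recursive hull whose input contains its vertices, so it is reported.

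Conversely, let $f$ be a facet of $\conv(S\cup P_i)$ with a vertex in $P_i$. Its closed outer halfspace meets $P_i$, so by (iii) it meets no other $P_j$. Hence $f$ is a facet of $\conv(P)$. A triple reported in Line~5 has each $P_i$ on the same side as $\conv(S)$, so it too is a facet of $\conv(P)$.

Line~5 sorts $O(m|S|)$ triples, which takes $O(n)$ time by (i). With $n_i=|S\cup P_i|$ we have $\sum_in_i\le n(1+n^{-\gamma/3})$, and so the running time satisfies
\[
\frac{T(n)}{n}\ \le\ \bigl(1+n^{-\gamma/3}\bigr)\max_i\frac{T(n_i)}{n_i}+O(\varphi(n)).
\]
Unroll this along the maximising subproblems. Since $n_i\le n^{1-\gamma/2}$, there are $O(\log\log n)$ steps. The sizes along the way decrease at least geometrically, so the product of the factors $1+n^{-\gamma/3}$ is $O(1)$. Finally, radix sorting the edges by the indices of their endpoints gives the adjacencies in $O(n)$ time.
\end{proof}

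\section{A partition tree that reads few bits}\label{sec:tree}

We now work in any fixed dimension $d$. We identify a point $p$ with the vector $(p,1)\in\Z^D$, so that hyperplanes become non-zero linear forms and any $D$ input vectors are independent. Let $4\le r\le n^\delta$. We choose a large power of two $C$, then a large constant $t_0$, and finally a small $\delta>0$, all depending only on $d$. Note that a small $\delta$ forces $n$ to be large. Let
\[
t=\text{the least power of two that is at least }\max\{t_0,\,5\log 4r\},\qquad K=CU/t.
\]
Then $t=O(\log r)$ and $t\le\log n\le U$. So $K\ge C$ is a power of two, and $tK=O(w)$.

\paragraph{Frames and sketches.}
The tree has depth $t$. Each node $u$ has a convex \emph{cell} $C_u\subseteq\R^D$ and an invertible $D\times D$ matrix $M_u$, its \emph{frame}. Every point $q$ that reaches $u$ will satisfy
\begin{equation}\label{eq:inv}
q\in C_u\qquad\text{and}\qquad\|M_uq\|_\infty\le1.
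\end{equation}
All points start at the root, which has cell $\R^D$ and frame $2^{-U}I$. A \emph{sketch} of $q$ at $u$ with \emph{precision} $p$ is a vector $z\in\Z^D$ with $\|z-2^pM_uq\|_\infty\le2$.

\begin{definition}
The \emph{wedge} of $g,g'\in\R^D$ is $W(g,g')=\{z:g\cdot z>0>g'\cdot z\}$. A subset $R$ of a multiset $Y\subset\Z^D$ is a \emph{guide} for $Y$ if every wedge $W(g,g')$ with $g,g'\in G(R)$ either meets $R$ or contains at most $|Y|/(2D^2)$ elements of $Y$.
\end{definition}

Wedges have bounded VC-dimension. By the $\varepsilon$-net theorem~\cite{HW87}, for every constant $\varepsilon>0$ each multiset has a subset of constant size that meets all wedges containing more than an $\varepsilon$ fraction of it. In particular, guides of constant size exist.

\paragraph{Expanding a node.}
Some points that reach a node $u$ may be \emph{dropped}; they go no further. If $u$ has depth less than $t$ and points remain, we \emph{expand} $u$, and we will make sure that at least $D$ points remain in this case. The expansion receives a sketch of precision $4K$ for each remaining point. It computes a guide $R$ of constant size for these sketches and sets $G_u=G(R)$. This is a constant number of vectors with $O(K)$-bit entries. A point with sketch $z$ then moves to a child as follows.
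\begin{itemize}
\item Case 1: $|g\cdot z|>2\|g\|_1$ for all $g\in G_u$. The point moves to the \emph{sign child} named by the set $G^+=\{g\in G_u:g\cdot z>0\}$. This child has frame $M_u$ and cell $\{x\in C_u:g\cdot M_ux>0\text{ for all }g\in G^+\}$.
\item Case 2: otherwise, let $g$ be the first vector of $G_u$ with $|g\cdot z|\le2\|g\|_1$. The point moves to the \emph{zoom child} named by $g$. This child has cell $C_u$ and frame $A_gM_u$. Here $A_g$ is the identity matrix with row $i$ replaced by $2^Kg/\|g\|_1$, where $i$ is the position of an entry of $g$ of largest absolute value.
\end{itemize}
The number of children is bounded in terms of $d$ alone. Let $\zeta(u)$ count the zoom children on the path from the root to $u$.

\begin{lemma}\label{lem:zoom}
Condition~\eqref{eq:inv} is maintained, and $\zeta(u)\le t/5+1$ for every node $u$. Each frame is an integer matrix divided by an integer, all of $O(w)$ bits.
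\end{lemma}
\begin{proof}
For a sketch $z$ of $q$ we have $|g\cdot z-2^{4K}g\cdot M_uq|\le2\|g\|_1$. In Case~1, the product $g\cdot M_uq$ therefore has the sign of $g\cdot z$. In Case~2, we get $|g\cdot M_uq|\le2^{2-4K}\|g\|_1$, so the one changed coordinate of $A_gM_uq$ has absolute value at most $2^{2-3K}\le1$. This proves~\eqref{eq:inv}.

We have $|\det A_g|\ge2^K/D\ge2^{K/2}$, and hence $|\det M_u|\ge2^{\zeta(u)K/2-DU}$. If $u$ is expanded, it holds $D$ independent integer vectors $q_1,\dots,q_D$, and~\eqref{eq:inv} gives
\[
|\det M_u|\ \le\ |\det(M_uq_1,\dots,M_uq_D)|\ \le\ D!.
\]
Thus $\zeta(u)\le2(DU+\log D!)/K\le t/5$ for large $C$. Every node other than the root has an expanded parent. Finally, each of the at most $t$ factors $A_g$ of a frame adds $O(K)$ bits, and $U+tK=O(w)$.
\end{proof}

A linear form $\ell$ \emph{crosses} a node $u$ if it vanishes somewhere on $C_u$. At each crossed node, half of the points either escape from $\ell$ or use up one of their few zooms. This yields the crossing bound.

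\begin{lemma}\label{lem:cross}
For every non-zero linear form $\ell$, at most $n/(2r)$ points reach nodes of depth $t$ that are crossed by $\ell$.
\end{lemma}
\begin{proof}
Let $u$ be expanded with $N$ points and guide $R$. Write $\ell(x)=a\cdot M_ux$, and apply Lemma~\ref{lem:cara} to $a$ and $R$ to obtain vectors $g_i\in G_u$. None of the at most $D^2$ wedges $W(g_i,g_j)$ meets $R$. So together they contain at most $N/2$ of the sketches.

Consider a point whose sketch $z$ is in none of these wedges and which moves to a sign child. Then all $g_i\cdot z$ are non-zero and have the same sign. Since $G_u=-G_u$, all the forms $x\mapsto g_i\cdot M_ux$ have this sign throughout the cell of the child, and so does their positive combination $\ell$. Hence at most $N/2$ points move to crossed sign children.

Give a point at a node $u$ the weight $2^{-\zeta(u)}$ if $u$ is crossed, and weight zero otherwise. Children of uncrossed nodes are uncrossed, and a zoom halves the weight. So the total weight shrinks by a factor of at most $\frac12+\frac14$ from each depth to the next, and is at most $(3/4)^tn$ at depth $t$. By Lemma~\ref{lem:zoom}, the number of points in question is at most
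\[
2^{t/5+1}(3/4)^tn\ \le\ 2^{1-t/5}n\ \le\ n/(2r).\qedhere
\]
\end{proof}

\section{A deterministic $O(n(\log\log r)^2)$ partition algorithm}\label{sec:build}

A point passes $t$ nodes, so a node may spend only about $1/t$ time per point. We first find guides at this speed, and then show how to supply every node with its sketches in packed form.

For a power of two $\tau\le t$, a \emph{$\tau$-row} is a row of vectors with $t/\tau$ lanes of width $B_\tau=cp_\tau$, each lane holding a sketch of precision $p_\tau=4\tau K$. Here $c$ is a power of two that is large in terms of $d$. Every $\tau$-row has $O(tK)=O(w)$ bits.

\paragraph{Finding guides.}
We need orientation tests among the packed points themselves, and hence lane-wise products of two rows. The machine has no such instruction. It can, however, convolve two rows, and a Fourier transform turns convolution into the product that we want. The first modulus below is that of Sch\"onhage and Strassen~\cite{SS71}.

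\begin{lemma}\label{lem:mult}
Let $k\ge2$, and let the lane width be at least a sufficiently large constant times $b+\log k$. After $k^{O(1)}$ preprocessing time, we can compute the entry-wise product of two blocks, whose entries have absolute value below $2^b$, in $O(k\log k)$ time.
\end{lemma}
\begin{proof}
We first find an odd modulus $m$ with $2^{2b+1}<m\le2^{O(b+\log k)}$ and an $\omega$ with $\omega^{k/2}\equiv-1\pmod m$.
\begin{itemize}
\item If $k\le2b+2$, take $\omega=2^{\lceil(4b+2)/k\rceil}$ and $m=\omega^{k/2}+1$.
\item Otherwise, search for a prime $\pi\equiv1\pmod k$. By Linnik's theorem~\cite{Linnik44} there is one with $\pi\le k^{O(1)}$. Find $\omega_0$ with $\omega_0^{k/2}\equiv-1\pmod\pi$. Let $m=\pi^e$ be the least power of $\pi$ above $2^{2b+1}$, and take $\omega=\omega_0^{\pi^{e-1}}\bmod m$.
\end{itemize}
Both cases take $k^{O(1)}$ time. We can reduce all lanes of a row modulo $m$ in constant time. Indeed, for $0\le x<2^s$ and $\mu=\lfloor2^s/m\rfloor$, the number $x-m\lfloor x\mu/2^s\rfloor$ lies in $[0,2m)$, and one conditional subtraction finishes the job. Negative entries are first shifted by a multiple of $m$.

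Let $F$ be the Fourier transform of length $k$ over $\Z/m\Z$ with root $\omega$. To apply $F$ or $F^{-1}$ to every row of a block, we transpose the block, run the fast Fourier transform with whole rows as operands, and transpose back. Each butterfly multiplies a row by a common integer, so this takes $O(k\log k)$ time.

For vectors $x,y$ with entry-wise product $x\circ y$, the cyclic convolution of $Fx$ and $Fy$ equals $kF(x\circ y)$. To convolve two rows with entries in $[0,m)$, remove the offsets, multiply the rows as integers, and add the upper $k$ lanes to the lower $k$. No lane overflows, as all sums are below $km^2$. Reducing, applying $F^{-1}$ and multiplying by $k^{-1}\bmod m$ gives $x\circ y$ modulo $m$. Since its entries have absolute value below $m/2$, this determines them.
\end{proof}

\begin{lemma}\label{lem:guide}
Given $N\le n$ sketches in $N/t$ full $1$-rows, we can compute a guide of constant size for them in $O\bigl(\frac Nt\log^2t\bigr)+\log^{O(1)}n$ time.
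\end{lemma}
\begin{proof}
\emph{Halving without branching.} We use the following standard consequence of the method of conditional probabilities~\cite{Chazelle00}. Given the incidence matrix of $L$ subsets of an $s$-element set, with $s$ even, one can select in polynomial time exactly $s/2$ elements so that the fraction of elements in each subset changes by $O(\sqrt{(\log 2L)/s})$.

Let $Y$ be a group of $s$ sketches. By Lemma~\ref{lem:cara}, every set $\{z\in Y:a\cdot z>0\}$ is a union of at most $D$ sets $\{z\in Y:g\cdot z>0\}$ with $g\in G(Y)$. A wedge cuts out the intersection of two such unions. All these intersections form a list of $s^{O(1)}$ subsets, indexed by tuples of positions. Their incidence matrix is a simple Boolean function of the signs of the $D\times D$ determinants formed from $Y$ and the standard basis.

The selection algorithm runs in polynomial time, so it can be turned into a Boolean circuit in time $s^{O(1)}$. Gates can be simulated by arithmetic on $0$ and $1$, and each selected sketch is a sum of inputs multiplied by bits. We obtain a straight-line program with $s^{O(1)}$ additions, subtractions, multiplications and sign tests on integers of $b=O(K)$ bits. It halves any group of $s$ sketches and changes the fraction in any wedge by $O(s^{-1/3})$.

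\emph{Running it on blocks.} Let $\sigma=\Theta(\log t)$ be a sufficiently large power of two, and let $k=t/\sigma\ge2$. By masking, split each $1$-row into $\sigma$ rows with $k$ lanes of width $\sigma B_1$. These lanes are wide enough for Lemma~\ref{lem:mult}. So one instruction of the program takes $O(k\log k)$ time on $k^2$ groups at once.

We proceed in stages $i=1,2,\dots$ for as long as at least $\log^{10}n$ sketches remain. Stage $i$ uses the group size $s_i=s_0i^6$, where $s_0$ is a large even constant. It arranges the rows into batches of $s_i$ blocks and discards the fewer than $s_ik^2$ sketches left over. In a batch, the sketches at the same position of the $s_i$ blocks form a group, and the program turns the batch into $s_i/2$ blocks. The total time is
\[
\sum_i\frac{N}{2^{i-1}k^2}\cdot s_i^{O(1)}\cdot k\log k\ =\ O\Bigl(\frac Nk\log k\Bigr)\ =\ O\Bigl(\frac Nt\log^2t\Bigr),
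\]
plus $\log^{O(1)}n$ for preparing the programs and masks.

There are at most $\log n$ stages, and $k\le\log n$. Halving and discarding together change the fraction of sketches in any wedge by at most
\[
\sum_{i\le\log n}\Bigl(O(s_i^{-1/3})+\frac{s_ik^2}{\log^{10}n}\Bigr)\ =\ O\Bigl(s_0^{-1/3}+\frac{s_0}{\log n}\Bigr)\ \le\ \frac1{4D^2},
\]
since $s_0$ is large and $n$ is large in terms of $s_0$.

Unpack the fewer than $\log^{10}n$ remaining sketches. By trying all subsets of constant size, find one that satisfies the guide condition for them with $4D^2$ in place of $2D^2$. It exists by the $\varepsilon$-net theorem, and it is a guide for the original sketches.
\end{proof}

\paragraph{Supplying the sketches.}
Recomputing each sketch from the input would cost constant time per point and node. We avoid this by noting that a sketch of precision $p_\tau$ is good for $\tau$ further steps. For a matrix $A$, let $\|A\|_\infty$ be its largest absolute row sum. Floors are taken entry by entry.

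\begin{lemma}\label{lem:transfer}
Let $\tau\ge2$ and $p=p_\tau$. Suppose that $q$ has sketch $z$ of precision $p$ at $u$, and reaches a node $v$ at most $\tau/2$ levels below $u$. Let $\tilde A=\lfloor2^pM_vM_u^{-1}\rfloor$. Then $\lfloor\tilde Az/2^{3p/2}\rfloor$ is a sketch of $q$ at $v$ of precision $p_{\tau/2}=p/2$.
\end{lemma}
\begin{proof}
The matrix $A=M_vM_u^{-1}$ is a product of at most $\tau/2$ matrices $A_g$, each of norm $2^K$. So $\|A\|_\infty\le2^{p/8}$. Using $\|z\|_\infty\le2^p+2$, we get
\begin{align*}
\|\tilde Az-2^{2p}M_vq\|_\infty\ &\le\ \|(\tilde A-2^pA)z\|_\infty+2^p\|A(z-2^pM_uq)\|_\infty\\
&\le\ D(2^p+2)+2^{9p/8+1}\ \le\ 4D\cdot2^{9p/8}.
\end{align*}
After division by $2^{3p/2}$ and rounding, the error is at most $1+4D\cdot2^{-3p/8}\le2$.
\end{proof}

All intermediate values here have $O(p)$ bits and fit in a lane of width $B_\tau$. As $\tilde A$ is the same for all lanes, the map takes constant time per row.

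We name the children of a node by non-zero $\alpha$-bit symbols, where $\alpha\le C$ is a constant power of two. The symbol $0$ means that the point has been dropped. A \emph{route} of length $\tau$ lists the next $\tau$ symbols of a point and fits in a lane of width $B_\tau$. Algorithm~\ref{alg:advance} computes the routes and builds the tree as it goes. Once a point is dropped, the rest of its route is $0$.

\begin{algorithm}
\caption{\textsc{Advance}$(u,\tau,X)$}\label{alg:advance}
\begin{algorithmic}[1]
\Require Node $u$, power of two $\tau$, non-empty list $X$ of full $\tau$-rows of sketches at $u$
\Ensure For each lane of $X$, the route of length $\tau$ of its point
\State If $\tau=1$, find a guide by Lemma~\ref{lem:guide}, expand $u$, and return the symbols.
\State Obtain the first halves of the routes from \textsc{Descend}$(u,X)$.
\State Group the lanes by these halves, using Lemma~\ref{lem:group}. Drop the points in rows set aside.
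\For{each node $v$ that lies $\tau/2$ levels below $u$ and has a non-empty group $X_v$ of rows}
\State Obtain the second halves of their routes from \textsc{Descend}$(v,X_v)$.
\EndFor
\State Reverse the grouping, concatenate the two halves in each lane, and return.
\Statex
\Procedure{Descend}{$v,X'$}
\State Convert the sketches in $X'$ to sketches at $v$ of precision $p_{\tau/2}$, by Lemma~\ref{lem:transfer}.
\State Interleave the rows in pairs. If one row is left over, drop its points.
\State If any $(\tau/2)$-rows result, call \textsc{Advance}$(v,\tau/2,\cdot)$ on them.
\State Separate the returned rows of routes, and return them in the order of $X'$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:partition}
For every $d$ there is a $\delta>0$ with the following property. Given $n$ points of $\Z^d$ in general position and $4\le r\le n^\delta$, we can deterministically compute an $r$-partition of size $r^{O(1)}$ in $O(n(\log\log r)^2)$ time.
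\end{theorem}
\begin{proof}
Put the sketch $2^{p_t-U}q$ of each point $q$ into a $t$-row of its own, and call \textsc{Advance} on the root with $\tau=t$.

\emph{The tree is as in Section~\ref{sec:tree}.} A call with parameter $\tau$ starts at a depth divisible by $\tau$. A call for $(v,\tau/2)$ can only be made by a call for $(u,\tau)$ in which $u$ is the lowest ancestor of $v$, possibly $v$ itself, at such a depth. That call makes it at most once. By induction, there is at most one call for each node and each $\tau$. In particular, each node is expanded at most once, with all the points that go on from it. They fill at least one $1$-row, so there are at least $t\ge D$ of them. By induction over the execution, Lemma~\ref{lem:zoom} maintains~\eqref{eq:inv} and Lemma~\ref{lem:transfer} supplies valid sketches.

\emph{The partition.} The tree has $2^{O(t)}$ nodes, so there are $2^{O(t)}$ calls. In Line~3 we have $k=t/\tau$ lanes and labels of $y=\alpha\tau/2$ bits. Thus $B_\tau/y$ is a power of two and $ky=O(t)$. Each call therefore drops $2^{O(t)}$ points. In total, $2^{O(t)}=r^{O(1)}$ points are dropped, which is at most $n/(2r)$ if $\delta$ is small.

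The dropped points form one class, whose cell is $\R^d$. We bucket the other points by their routes. Each node $u$ of depth $t$ gives one class, whose cell is $\{p:(p,1)\in C_u\}$. It is defined by $O(t)$ strict inequalities, with $O(w)$-bit integer coefficients after clearing denominators. By Lemma~\ref{lem:cross}, this is an $r$-partition of size $2^{O(t)}=r^{O(1)}$.

\emph{Running time.} Fix $\tau$. A point takes part in at most $t/\tau$ calls with this parameter, and occupies a $\tau/t$ fraction of a row in each. So these calls receive at most $n$ rows in total. For $\tau>1$, a row costs $O(\log t)$ time outside the recursive calls, by Lemma~\ref{lem:group}. There are $\log t$ such values of $\tau$. For $\tau=1$, a row costs $O(\log^2t)$ time in Lemma~\ref{lem:guide}. Its symbols then take constant time, since they come from a constant number of lane-wise comparisons of products $g\cdot z$ with common vectors $g$.

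Each call spends a further $2^{O(t)}+\log^{O(1)}n$ time on buckets, masks, frames and the final search for a guide. The total is $O(n\log^2t)+2^{O(t)}\log^{O(1)}n$, which is $O(n(\log\log r)^2)$ if $\delta$ is small.
\end{proof}

Applying Theorem~\ref{thm:reduction} with $\varphi(n)=\max\{1,\log\log n\}^2$ solves Problem~\ref{prob:main}.

\begin{theorem}\label{thm:main}
On a word RAM with any word size $w\ge\log n$, the convex hull of $n$ points of $\Z^3$ in general position, with $O(w)$-bit coordinates, can be computed deterministically in $O(n(\log\log n)^3)$ time.
\end{theorem}

\paragraph{Remarks.}
The three factors of $\log\log n$ come from the depth of Algorithm~\ref{alg:hull}, the depth of Algorithm~\ref{alg:advance}, and transposition. The recursion of~\cite{CP2} loses a constant factor with each level of bootstrapping, which explains the form of its bound. Here all levels of precision follow the same path in the same tree, so their costs add up rather than multiply. The hidden constants are very large.

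The speed-up needs integer coordinates, and says nothing about the real-valued promise problem of~\cite{Promise26}. We do not know whether three-dimensional hulls are as easy as integer sorting.

\appendix

\section{Output-Sensitive Hulls and Approximations}\label{app}

\begin{corollary}
In the setting of Theorem~\ref{thm:main}, a hull with $h$ vertices can be computed deterministically in $O(n(\log\log h)^3)$ time.
\end{corollary}
\begin{proof}
Chan~\cite{Chan96} shows the following. Given the hulls of $\lceil n/s\rceil$ groups of at most $s\le n$ points that make up $P$, and a number $H$, one can compute $\conv(P)$ or detect that $h>H$ in $O(n+H(n/s)\log s)$ time, deterministically.

In round $i=0,1,\dots$, let $H=2^{2^{2^i}}$. If $H^2\ge n$, apply Theorem~\ref{thm:main} to $P$. Otherwise, apply it to groups of size $s=H^2$ and run Chan's procedure. Round $i$ takes $O(8^in)$ time. It is reached only if $i=0$ or the previous guess was below $h$, so $2^i=O(\log\log h)$. The costs form a geometric series.
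\end{proof}

\paragraph{Degenerate inputs.}
Following~\cite{EC95}, add $\eta(i,i^2,\dots,i^d)$ to the $i$th point, where $\eta=2^{-C'U}$ for a large constant $C'$. Each orientation determinant becomes a polynomial in $\eta$ with $O(U)$-bit integer coefficients, and its leading coefficient is a non-zero Vandermonde determinant. So the perturbed points are in general position, and all non-zero orientations keep their signs. After scaling by $1/\eta$, the coordinates are again $O(w)$-bit integers. Theorem~\ref{thm:main} thus supports the usual perturbation scheme at no asymptotic cost. The same scheme removes the general position assumption from our last result.

\begin{corollary}
Fix $d$ and $j$. Let the ranges be the Boolean combinations of at most $j$ real polynomial inequalities of degree at most $j$ in $d$ variables. There is a $\delta>0$ such that, for any $n$ points of $\Z^d$ and $4\le r\le n^\delta$, we can deterministically compute in $O(n(\log\log r)^2)$ time a weighted subset of size $r^{O(1)}$ whose weight in each range differs by at most $n/r$ from the number of points in that range.
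\end{corollary}
\begin{proof}
Lift each point to the vector of its non-constant monomials of degree at most $j$, and perturb the lifted points as above. For any set cut off by one inequality, some affine function is at least $1$ on its lifted points and at most $-1$ on the other lifted points. By Cramer's rule, there is such a function with coefficients of absolute value $2^{O(U)}$. For large $C'$, it has the same signs on the perturbed points. Membership in a range is therefore determined by the signs of at most $j$ affine functions on the perturbed points.

Compute a $(jr)$-partition of the perturbed points by Theorem~\ref{thm:partition}. Take one point from each class, weighted by the size of the class. Only classes whose cells meet one of the $j$ hyperplanes contribute to the error, and they contain at most $n/r$ points.
\end{proof}

\end{document}
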